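\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
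\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Pseudohyperbolic attractors]{Finitely many physical measures for pseudohyperbolic attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a dense set of diffeomorphisms with a pseudohyperbolic attractor have finitely many physical measures, whose basins cover almost every point of the trapping region. This is the finiteness statement of Palis' conjecture for these attractors, in every dimension and every $C^r$ topology. Nothing is assumed about the signs of the central exponents or the smoothness of the stable foliation. The proof uses weighted sums over the preimages of a stable plaque. It applies to periodically forced Lorenz attractors and to dissipative perturbations of conservative partially hyperbolic diffeomorphisms.
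\end{abstract}

\maketitle

\section{Introduction}

This paper concerns attractors which expand volume, but not necessarily length, in the directions transverse to a strong stable foliation. We ask two questions about them. Do the time averages of almost every orbit converge? If so, are there only finitely many limits? Palis \cite{Pal00} conjectured that both answers are positive for a dense set of dynamical systems. We prove this within the class of attractors just described.

Let $M$ be a closed Riemannian manifold of dimension $d$, with volume $m$. The \emph{basin} of an invariant probability $\mu$ of a diffeomorphism $f$ is the set of points $x$ for which $\frac1n\sum_{t<n}\delta_{f^tx}$ converges to $\mu$. The measure is \emph{physical} if its basin has positive volume.

Let $U\subset M$ be an open set with $f(\overline U)\subset U$. The attractor $\Lambda=\bigcap_{n\ge0}f^n(\overline U)$ is \emph{pseudohyperbolic} if there are a continuous invariant splitting $T_\Lambda M=E^s\oplus E^{cu}$ into non-zero bundles and constants $C>0$, $0<\theta<1$ such that
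\begin{gather*}
\|Df^n|E^s_x\|\le C\theta^n,\qquad
\|Df^n|E^s_x\|\,\|Df^{-n}|E^{cu}_{f^nx}\|\le C\theta^n,\\
|\det (Df^n|E^{cu}_x)|\ge C^{-1}\theta^{-n}
\end{gather*}
for all $x\in\Lambda$ and $n\ge1$. Transitivity is not required, and $U=M$ is allowed. The $C^r$ diffeomorphisms with these properties form a $C^1$-open set, which we denote by $\cP^r(U)$.

\begin{theorem}\label{thm:main}
Let $1\le r\le\infty$. Every $f\in\cP^r(U)$ can be $C^r$-approximated by a $C^\infty$ diffeomorphism having finitely many ergodic physical measures whose basins cover $m$-almost every point of $U$.
\end{theorem}

\begin{remark}
The conclusion holds almost surely in an explicit random family of perturbations (Theorem~\ref{thm:random}). We do not prove that it holds on an open set. Nor do we treat stochastic stability, which is a further part of Palis' conjecture, or the conditional measures on unstable manifolds.
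\end{remark}

Volume expansion is automatic near conservative maps. This gives the following consequence, with no hypothesis of accessibility or bunching and no restriction on the dimension of the centre.

\begin{corollary}\label{cor:conservative}
Let $f$ be a volume preserving diffeomorphism with a dominated splitting $TM=E^s\oplus E^{cu}$, where $E^s\neq0$ is uniformly contracted. Then $f$ has a $C^1$ neighbourhood, in the space of all diffeomorphisms, in which the conclusion of Theorem~\ref{thm:main} with $U=M$ holds on a $C^r$-dense set, for every $1\le r\le\infty$.
\end{corollary}

\medskip

Pseudohyperbolicity was introduced by Turaev and Shilnikov \cite{TS98,TS08} to describe attractors which remain chaotic under perturbation although they may contain homoclinic tangencies; see also \cite{GKT21}. Volume expansion gives every invariant measure a positive Lyapunov exponent. The other exponents along $E^{cu}$ may have either sign or vanish, and $E^{cu}$ need not contain a uniformly expanded subbundle.

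The standard constructions of physical measures require control of these signs. Alves, Bonatti and Viana \cite{ABV00} assume non-uniform expansion along all of $E^{cu}$. Bonatti and Viana \cite{BV00} assume a strong unstable bundle and negative central exponents. For singular-hyperbolic flows in dimension three one can pass to a cross-section and then to a one-dimensional quotient \cite{APPV09}, but a periodic forcing destroys this reduction. Special neighbourhoods of time-one maps of Anosov flows are studied in \cite{Dol04,TZ26}.

The closest earlier work is that of Tsujii. He proved finiteness of physical measures for generic, sufficiently smooth, partially hyperbolic endomorphisms of surfaces \cite{Tsu05}. He also showed that volume expansion together with a transversality condition yields absolutely continuous invariant measures for non-invertible maps \cite{Tsu01,AGT06,Tsu23}. Bortolotti \cite{Bor19} carried the method of \cite{Tsu05} to certain attractors in dimension three with a Lipschitz stable foliation. These arguments compare the directions of different inverse branches, and so they need a regular quotient by the stable foliation. In our setting that quotient is only H\"older. Related conditions of expansion on average appear in \cite{DD25} for random maps and in \cite{COSY26} for partially hyperbolic ones. To our knowledge, Theorem~\ref{thm:main} is new already for $d=3$.

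Our weighted sums over preimages resemble those of Andersson \cite{And26}; see also \cite{ACS25}. For a conservative endomorphism, he gives each preimage $x'$ of a point the weight $|\det Df(x')|^{-1}$, and deduces the behaviour of almost every orbit from an estimate valid on every fibre. In his examples the estimate holds because few preimages of any point fall in a bad strip. A point has only one preimage under a diffeomorphism, but a stable plaque has exponentially many preimage plaques. We weight them by the inverse of the transverse Jacobian. The bad preimages are now the recurrent ones, on which a local perturbation acts more than once. Their weight is small (Section~\ref{sec:plaques}), and the others respond independently to a random perturbation (Section~\ref{sec:random}). Since our maps are dissipative, the weights do not add up to one. We first prove that their sum grows subexponentially (Section~\ref{sec:growth}). We then show that the dynamics smooths densities across the stable foliation (Section~\ref{sec:smoothing}), which gives the theorem (Section~\ref{sec:physical}).

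Some ingredients are borrowed. Averaging moments over parameters is the transversality method, as in \cite{PS96,Tsu01}. Integrating densities along stable discs follows \cite{GL06}, and the need to separate recurrent from non-recurrent orbits in a $C^r$ perturbation is central to \cite{KH07}. The last step combines constrictiveness \cite{LLY84} with the proof of the ergodic theorem in \cite{KW82}.

\subsection*{Use of AI tools}
This paper, including its proofs, was produced by an AI language model. It has not been refereed.

\section{Stable plaques and their preimages}\label{sec:plaques}

In this section we define the weights and show that recurrent preimages carry little weight. Nothing here is random.

\subsection{The stable foliation}

Fix $f\in\cP^\infty(U)$ and put $s=\dim E^s$. Choose the metric so that $\|Df|E^s\|<1$ on $\Lambda$, and embed $M$ in some $\R^{\bar d}$. Under any map close to $f$, every point of $U$ enters $f^N(U)$ within $N+1$ steps. We may therefore replace $U$ by $f^N(U)$ and assume that it is a small neighbourhood of $\Lambda$.

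Let $\cU$ be a set of $C^\infty$ diffeomorphisms which is bounded in every $C^k$ norm and lies in a small $C^1$ neighbourhood of $f$. The letters $C$ and $c_0$ denote large and small positive constants. They depend only on $f$ and $\cU$ and may change from line to line. Two discs are \emph{$\sigma$-close} if some diffeomorphism from one onto the other is within $\sigma$ of the inclusion in the $C^1$ norm.

Each $g\in\cU$ has an invariant strong stable foliation on a fixed neighbourhood of $\overline U$. We write $E^s$ for its tangent bundle, $\vol$ for the volume on its leaves, and $W_R(x)$ for the ball of radius $R$ about $x$ in its leaf. Let
\[
J_n(y)=\frac{|\det Dg^n(y)|}{|\det (Dg^n|E^s_y)|}
\]
be the transverse Jacobian. We use the following standard facts; see \cite{HPS77,PSW97} for the first three, \cite{PS72,BP74} for the last, and \cite{AM17} for the extension of the foliation to a trapping region. There are $R_0>0$, $\lambda>1$ and $0<\alpha\le1$ such that, uniformly in $g\in\cU$, $x,x'\in U$ and $R\le R_0$:

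\begin{enumerate}[label=(S\arabic*)]
\item $W_{R_0}(x)$ is an embedded disc with bounded $C^k$ geometry for every $k$. On it, the leaf distance is at most twice the distance in $M$, and it is uniformly contracted by $g$.
\item $J_n(x)\ge C^{-1}\lambda^n$, and $C^{-1}\le J_n(y)/J_n(x)\le C$ for $y\in W_{R_0}(x)$.
\item $W_R(x)$ and $W_R(x')$ are $C\dist(x,x')^\alpha$-close. If $g'\in\cU$ agrees with $g$ on $W_R(g^\tau x)$ for $0\le\tau\le L$, then the discs $W_R(x)$ of $g$ and of $g'$ are $Ce^{-\alpha L}$-close.
\item In a foliation box, the conditional measures of $m$ on the leaves have densities with respect to $\vol$ whose logarithms are $\alpha$-H\"older along the leaves.
\end{enumerate}

The second part of (S3) is the contraction of the graph transform. Indeed, the first $L$ iterates under $g'$ of the disc of $g$ are tangent to the stable cone field. This gives $C^0$ closeness to the leaf of $g'$, and interpolation with (S1) gives closeness of the derivatives.

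Let $K\ge2$ be a Lipschitz constant for all $g^{\pm1}$, $g\in\cU$. Fix $r_0\le R_0/(8K)$, let $U_1$ be the $r_0$-neighbourhood of $U$, and let $U_0$ be the set of points at distance more than $r_0$ from $M\setminus U$. We take $r_0$ and $\cU$ so small that $g(U_1)$ is always at distance more than $2r_0$ from $M\setminus U$. We call $W(x)=W_{r_0}(x)$ the \emph{plaque} of $x$, and
\[
T_L(g,x)=\bigcup_{0\le\tau\le L}W(g^\tau x)
\]
its \emph{tube} of length $L$.

\subsection{Weights of preimages}

The transfer operator of $g$ is $\cL u=(u/|\det Dg|)\circ g^{-1}$. For $x\in U$ and $n\ge0$, let $\w_{x,n}$ be the measure $J_n^{-1}\vol$ on $U\cap g^{-n}W(x)$. If $u$ vanishes outside $U$, a change of variables gives
\[
\int u\,d\w_{x,n}=\int_{W(x)}\cL^nu\,d\vol .
\]
The total weight is measured by
\[
S(n)=\max\Big\{1,\ \sup_{x\in U,\ t\le n}\w_{x,t}(U)\Big\}.
\]
Clearly $S(n)\le e^{C(n+1)}$. We have $\cL\one_{U_1}\le C\one_U$, and $U\cap W_{2r_0}(x)$ is covered by boundedly many plaques centred in $U$. Hence
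\begin{equation}\label{eq:enlarge}
\int_{W_{2r_0}(x)}\cL^n\one_{U_1}\,d\vol\le CS(n).
\end{equation}

The next lemma writes $\w_{x,n}$ as a weighted sum over preimage plaques.

\begin{lemma}\label{lem:preimages}
Let $x\in U$ and $0\le t\le n$. Let $E\subset U\cap g^{-n}W(x)$ be a Borel set and put $Y=g^{n-t}E$. There are finitely many points $x_a\in Y$ such that
\[
\w_{x,n}(E)\le C\sum_a\frac{\w_{x_a,n-t}(E)}{J_t(x_a)}
\qquad\text{and}\qquad
\sum_a\frac1{J_t(x_a)}\le CS(t).
\]
If $\dist(g^\tau y,g^\tau y')\le4r_0$ for all $y,y'\in Y$ and $0\le\tau\le t$, then the last sum is at most $C\lambda^{-t}$.
\end{lemma}

\begin{proof}
Take a maximal set of points $x_a\in Y$ whose discs $W_{r_0/2}(x_a)$ are disjoint. Their plaques cover $Y$. The first inequality follows from $J_n=J_{n-t}\cdot J_t\circ g^{n-t}$ and (S2). The disjoint discs lie in $U_1\cap g^{-t}W_{2r_0}(x)$, so the second follows from (S2) and \eqref{eq:enlarge}.

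Now assume the extra hypothesis and let $y,y'\in Y$. The leaf distance between $g^ty$ and $g^ty'$ is at most $2r_0$. If it is at most $8r_0$ at time $\tau+1$, then it is at most $8Kr_0\le R_0$ at time $\tau$. By (S1) and the hypothesis it is then at most $8r_0$ at time $\tau$. Thus $Y\subset W_{8r_0}(y)$, the number of points $x_a$ is bounded, and (S2) applies.
\end{proof}

\subsection{Bounding the weight of recurrent preimages}

To a large integer $j$, called the \emph{scale}, we associate
\[
\rho=e^{-j},\qquad \ell=\Big\lfloor\frac{j}{4\log K}\Big\rfloor,\qquad \rho'=20K^\ell\rho .
\]
Then $\ell K^\ell\rho'\le r_0$.

\begin{definition}
Fix $n\ge\ell$ and a finite set $\Gamma\subset U$, and let $y\in U$. A time $i\in[0,n-\ell]$ is a \emph{return} of $y$ if $g^iy$ is within $\rho'$ of a plaque $W(p)$ with $p\in\Gamma$, or of a point $g^\tau y$ with $i<\tau\le n$. It is \emph{fresh} if $g^iy$ is at distance more than $10\rho$ from all these plaques and from all points $g^\tau y$ with $0\le\tau\le n$, $\tau\ne i$.
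\end{definition}

Let $\Pi(n,k)$ be the maximum of $S(t_0)\cdots S(t_k)$ over $t_0+\dots+t_k\le n$.

\begin{lemma}\label{lem:returns}
Let $x\in U$.
\begin{enumerate}[label=(\roman*)]
\item For every $p\in U$ and every Borel set $B$,
\[
\w_{x,n}\{y\in B:\dist(g^{n-\ell}y,W(p))\le\rho'\}\le C\lambda^{-\ell}\sup_{x'\in U}\w_{x',n-\ell}(B).
\]
\item The set of points having $k\ge1$ returns, pairwise at least $\ell$ apart, has $\w_{x,n}$-measure at most
\[
\big(Cn(n+|\Gamma|)\lambda^{-\ell}\big)^k\,\Pi(n,k).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $g^iy$ is within $\rho'$ of $W(p)$, then $g^{i+\tau}y$ is within $2r_0$ of $g^\tau p$ for $0\le\tau\le\ell$. So (i) follows from the last part of Lemma~\ref{lem:preimages}, with $t=\ell$.

For (ii), fix the return times $i_1<\dots<i_k$ and, for each of them, the plaque or later time responsible for it. There are at most $(n(n+|\Gamma|))^k$ choices. Apply Lemma~\ref{lem:preimages} repeatedly, going backwards from time $n$ and stopping at the times $i_a+\ell$ and $i_a$. A stretch of length $t$ outside the blocks $[i_a,i_a+\ell]$ contributes a factor $CS(t)$. It remains to see that each block contributes $C\lambda^{-\ell}$.

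When we reach the block $[i,i+\ell]$, the point $g^{i+\ell}y$ is confined to a known plaque $W(x')$. It suffices to show that $g^{i+\tau}y$, for $0\le\tau\le\ell$, is within $2r_0$ of a point which does not depend on $y$. For a return to a plaque this was shown above. Suppose instead that $g^iy$ is within $\rho'$ of $g^{i+b}y$, where $b\ge1$. Then
\[
\dist(g^{i+\tau}y,g^{i+\tau+b}y)\le K^\ell\rho'\qquad(0\le\tau\le\ell).
\]
Add $b$ to $\tau$ repeatedly until reaching a value $\tau'\ge\ell$. This takes at most $\ell$ steps, so $g^{i+\tau}y$ is within $r_0$ of $g^{i+\tau'}y$. The latter point is within $r_0$ of $g^{\tau'-\ell}x'$.
\end{proof}

\begin{lemma}\label{lem:fresh}
Let $n\ge48\ell$ and $k=\lceil n/(12\ell)\rceil$. If $y$ has no fresh time in $[n/2,n-\ell]$, then it has $k$ returns which are pairwise at least $\ell$ apart.
\end{lemma}

\begin{proof}
Suppose not. Then the returns are covered by fewer than $k$ intervals of $\ell$ consecutive integers. Consider the multiples $i$ of $2\ell$ in $[n/2,n-2\ell]$. There are at least $2k$ of them, and each covering interval meets at most one window $[i,i+\ell]$. So more than $k$ of these windows contain no return.

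For such a window, $i$ is neither fresh nor a return. Hence $g^iy$ is within $10\rho$ of $g^{i'}y$ for some $i'<i$, and $i'$ is a return. By the pigeonhole principle, two of these windows, say with $i_1<i_2$, satisfy $b:=|i_1'-i_2'|<\ell$. If $i_1'\le i_2'$, then $g^{i_1+b}y$ is within $\rho'$ of $g^{i_2}y$. If $i_2'<i_1'$, then $g^{i_1}y$ is within $\rho'$ of $g^{i_2+b}y$. In both cases $[i_1,i_1+\ell]$ contains a return, which is a contradiction.
\end{proof}

\section{Random perturbations}\label{sec:random}

For each scale $j$, choose a maximal $\rho$-separated set $\cC_j\subset M$, where $\rho=e^{-j}$. We regard the sets $\cC_j$ as disjoint index sets. The balls $B(c,\rho)$, $c\in\cC_j$, cover $M$, and the balls $B(c,5\rho)$ have bounded overlap. Choose smooth functions $\beta_c$, equal to $1$ on $B(c,2\rho)$ and to $0$ outside $B(c,3\rho)$, with $\|\beta_c\|_{C^k}\le C_k\rho^{-k}$.

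Let $\omega_c$ be independent random vectors in the unit ball of $\R^{\bar d}$, with a common smooth compactly supported density. Let $\pi$ be the nearest point projection onto $M$, and define
\[
g(y)=g_\omega(y)=\pi\Big(f(y)+\sum_{j\ge j_0}\ \sum_{c\in\cC_j}e^{-j^2}\beta_c(y)\,\omega_c\Big).
\]
The terms of scale $j$ have total $C^k$ norm at most $C_ke^{kj-j^2}$. Hence $g_\omega\to f$ in $C^\infty$ as $j_0\to\infty$, uniformly in $\omega$. For large $j_0$ we can therefore take $\cU$ to be the set of all $g_\omega$.

Smooth diffeomorphisms are dense in $\cP^r(U)$, so Theorem~\ref{thm:main} follows from the next, more precise, statement.

\begin{theorem}\label{thm:random}
If $j_0$ is large then, almost surely, $g_\omega$ has finitely many ergodic physical measures whose basins cover almost every point of $U$.
\end{theorem}

For a set $\bc\subset\cC_j$, let $g_\bc$ be the map obtained by setting $\omega_c=0$ for $c\in\bc$, and let $\cL_\bc$ be its transfer operator. This map belongs to $\cU$, does not depend on those variables, and agrees with $g$ outside the balls $B(c,3\rho)$, $c\in\bc$. We write $\E_c$ for integration in $\omega_c$ alone, and $\|u\|_{\Lip}$ for the supremum norm of $u$ plus its Lipschitz constant.

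\begin{lemma}\label{lem:kick}
Let $c\in\cC_j$, and let $u\ge0$ be a bounded Borel function which vanishes outside $B(c,2\rho)$ and does not depend on $\omega_c$. Then the function $p\mapsto\E_c\,\cL u(p)$ satisfies
\[
\|\E_c\,\cL u\|_{\Lip}\le e^{Cj^2}\int u\,dm .
\]
\end{lemma}

\begin{proof}
For $y\in B(c,2\rho)$ we have $g(y)=\pi(F(y)+e^{-j^2}\omega_c)$, where $F$ does not depend on $\omega_c$. Integrating along the fibres of $\pi$ shows that the law of $g(y)$ has a density $Q(y,\cdot)$, jointly continuous in both variables, with $\|Q(y,\cdot)\|_{\Lip}\le e^{Cj^2}$. We claim that
\[
\E_c\,\cL u(p)=\int Q(y,p)\,u(y)\,dm(y)\qquad\text{for every }p.
\]
If $u$ is continuous with compact support in the ball, both sides are continuous densities of the same measure, so they agree everywhere. For fixed $p$, both sides are integrals of $u$ against finite measures. The identity therefore extends to Borel $u$.
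\end{proof}

We also need to move integrals between nearby plaques. If two plaques $D,D'$, possibly of different maps in $\cU$, are $\sigma$-close, then
\begin{equation}\label{eq:lipmove}
\Big|\int_Du\,d\vol-\int_{D'}u\,d\vol\Big|\le C\sigma\|u\|_{\Lip}.
\end{equation}
For indicator functions we use the following substitute.

\begin{lemma}\label{lem:move}
Let $n$ be large, $t\le n$, and let $D,D'$ be $e^{-n^2}$-close. Let $E,E^+$ be Borel sets. Suppose that $E^+$ contains every point whose $g$-orbit stays $e^{-n}$-close to that of a point of $E$ at the times $0,\dots,t$. Then
\[
\int_D\cL^t\one_E\,d\vol\le2\int_{D'}\cL^t\one_{E^+}\,d\vol .
\]
\end{lemma}

\begin{proof}
The backward orbits of corresponding points of $D$ and $D'$ stay $K^ne^{-n^2}$-close for $t$ steps. The values of $|\det Dg^t|$ along them, and the volume elements of the discs, thus differ by factors $1+o(1)$.
\end{proof}

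\section{Growth of the total weight}\label{sec:growth}

A priori $S(n)$ may grow exponentially. We show that it does not, and that the weight is spread out over small balls. Put
\[
\Theta_n=\exp(n^{1/40}).
\]

\begin{proposition}\label{prop:growth}
For every large $n$ there is an event $\cG_n$, of probability at least $1-e^{-n^2}$, on which $S(n)\le\Theta_n$ and
\[
\w_{x,t}(B)\le\Theta_n\,m(B)
\]
for all $x\in U$, all $t\in[n/2,n]$ and all balls $B$ of radius $\exp(-\sqrt n)$.
\end{proposition}

\subsection{A recursive inequality}

Define
\[
\Phi(n)=\sup_{x\in U,\ z\in M}\epsilon^{-d}\,\w_{x,n}(B(z,\epsilon)),\qquad \epsilon=\exp(-n^{2/3}).
\]
Covering $U$ by such balls gives $\w_{x,n}(U)\le C\Phi(n)$.

\begin{lemma}\label{lem:recursion}
Use the scale $j=\lceil n^{1/100}\rceil$, and put
\[
k=\Big\lceil\frac n{12\ell}\Big\rceil,\qquad q=\lceil e^{\sqrt j}\rceil,\qquad \gamma=\frac{\log\lambda}{50}.
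\]
For large $n$, with probability at least $1-e^{-q}$,
\begin{equation}\label{eq:recursion}
\Phi(n)\le e^{Cj^2}S(n/2)+e^{-2\gamma n}\,\Pi(n,k).
\end{equation}
\end{lemma}

\begin{proof}
We first bound a sum over $q$-tuples of orbits, each of which meets its own random variable exactly once. We then show that this sum controls $\Phi(n)$.

Fix an $e^{-n^3}$-dense subset $\cN$ of $U$ with at most $e^{Cn^3}$ points. A \emph{configuration} consists of two points $\hat x,\hat z\in\cN$, centres $c_1,\dots,c_q\in\cC_j$ pairwise more than $6\rho$ apart, and times $i_1,\dots,i_q\in[n/2,n-\ell]$. Given a configuration, put
\[
\bc=\{c_1,\dots,c_q\},\qquad O=\bigcup_aB(c_a,3\rho),\qquad t_a=n-i_a-1,
\]
and let $D$ be the plaque of $\hat x$ for the map $g_\bc$. Define three sets:
\begin{itemize}
\item $E_a'$ consists of the $y\in U_1\cap B(\hat z,4\epsilon)$ with $g^\tau y\notin O$ for $0\le\tau<i_a$;
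\item $V_a$ consists of the $y\in U$ with $g^\tau y\notin O$ for $0\le\tau\le t_a$;
\item $E_a$ consists of the $y\in E_a'$ with $g^{i_a}y\in B(c_a,2\rho)$ and $g^{i_a+1}y\in V_a$.
\end{itemize}
Set
\[
F_a=\int_D\cL^n\one_{E_a}\,d\vol,\qquad G_a=1+\int_D\cL^{t_a}\one_{V_a}\,d\vol .
\]

Condition on all variables except $\omega_{c_1},\dots,\omega_{c_q}$. Orbits which avoid $O$ are orbits of $g_\bc$. So $D$, $E_a'$, $V_a$ and $G_a$ are now fixed, and
\[
\cL^n\one_{E_a}=\cL_\bc^{t_a}(\one_{V_a}\,\cL u_a),\qquad
u_a=\one_{B(c_a,2\rho)}\,\cL_\bc^{i_a}\one_{E_a'} .
\]
The function $u_a$ is also fixed, and $\int u_a\,dm\le C\epsilon^d$. On $B(c_a,2\rho)$, the only remaining variable on which $g$ depends is $\omega_{c_a}$. Hence the $F_a$ are conditionally independent, and Lemma~\ref{lem:kick} gives $\E_{c_a}F_a\le e^{Cj^2}\epsilon^dG_a$.

Let $X$ be the sum of $\prod_aF_a/G_a$ over all configurations. Their number is at most $e^{Cn^3}(Cn\rho^{-d})^q$, and $q\ge n^3$ for large $n$. By Markov's inequality, with probability at least $1-e^{-q}$,
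\begin{equation}\label{eq:X}
X\le(e^{Cj^2}\epsilon^d)^q .
\end{equation}

Now fix $g$ satisfying \eqref{eq:X}, a point $x\in U$ and a ball $B$ of radius $\epsilon$. Let $\w$ be the restriction of $\w_{x,n}$ to $B$, with total mass $|\w|$. If $|\w|\le2q\lambda^{-n/24}\Pi(n,k)$, then $\epsilon^{-d}|\w|\le e^{-2\gamma n}\Pi(n,k)$ for large $n$, and there is nothing to prove. So assume the opposite inequality.

Call a tuple $(y_1,\dots,y_q)$ \emph{good} if every $y_a$ has a fresh time $i_a\in[n/2,n-\ell]$ with respect to
\[
\Gamma_a=\{g^\tau x:0\le\tau\le n^3\}\cup\{g^\tau y_b:b\ne a,\ 0\le\tau\le n\}.
\]
For large $n$ we have $Cn(n+|\Gamma_a|)\le\lambda^{\ell/2}$. By Lemmas~\ref{lem:fresh} and~\ref{lem:returns}, when the other points are fixed, the set of $y_a$ without such a time has weight at most
\[
\lambda^{-k\ell/2}\Pi(n,k)\le\lambda^{-n/24}\Pi(n,k)\le\frac{|\w|}{2q}.
\]
Thus the good tuples have $\w^{\otimes q}$-measure at least $|\w|^q/2$.

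Choose $\hat x,\hat z\in\cN$ with $\dist(x,\hat x)\le e^{-n^3}$ and $B\subset B(\hat z,3\epsilon)$. To a good tuple, associate its fresh times $i_a$ and centres $c_a$ with $g^{i_a}y_a\in B(c_a,\rho)$. These data form a configuration. All the other points $g^\tau y_b$, $\tau\le n$, and the tube $T_{n^3}(g,x)$, stay at distance more than $9\rho$ from $c_a$. In particular $g_\bc=g$ on this tube. By (S3), the plaques $W(x)$ and $D$ are $e^{-n^2}$-close.

We apply Lemma~\ref{lem:move} twice. First, the good tuples associated with this configuration have measure at most $\prod_a2F_a$. Second, using \eqref{eq:enlarge},
\[
G_a\le1+2\int_{W(x)}\cL^{t_a}\one_{U_1}\,d\vol\le CS(n/2).
\]
Summing over the configurations which occur, we obtain
\[
\tfrac12|\w|^q\le(CS(n/2))^q\,X .
\]
With \eqref{eq:X} this gives $|\w|\le e^{Cj^2}S(n/2)\,\epsilon^d$.
\end{proof}

\subsection{Subexponential growth}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
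Let $\cG_n$ be the event that \eqref{eq:recursion} holds, with $t$ in place of $n$, for every $t$ with $(\log n)^{300}\le t\le n$. For these $t$ we have $q(t)\ge n^3$. So $\cG_n$ has probability at least $1-ne^{-n^3}\ge1-e^{-n^2}$. We work on this event. Call a number \emph{small} if it is at most $(\log n)^{C}$.

Suppose that
\begin{equation}\label{eq:ab}
S(t)\le e^{at+b}\qquad\text{for all }t\le n,
\end{equation}
where $b$ is small and $a\le C$. Then $\Pi(t,k)\le\exp(at+(k+1)b)$. Here $k=k(t)\le Ct^{99/100}$, so $(k+1)b\le\gamma t/2$ once $t$ exceeds a small number $t_1$. We may take $t_1\ge(\log n)^{300}$. For $t_1\le t\le n$ we get
\begin{equation}\label{eq:step}
\Phi(t)\le\exp(Ct^{1/50})\,S(t/2)+\exp\big((a-\tfrac32\gamma)t\big).
\end{equation}
If $a\ge\gamma$, this and \eqref{eq:ab} give $C\Phi(t)\le\exp((a-\gamma/4)t)$, after increasing $t_1$ to another small number. For $t<t_1$ we use the trivial bound on $S$. Hence \eqref{eq:ab} holds with $a-\gamma/4$ in place of $a$ and with a new small $b$.

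Initially \eqref{eq:ab} holds with $a=b=C$. After a number of repetitions which does not depend on $n$, it holds with $a<\gamma$. The last term of \eqref{eq:step} is then at most $1$, so
\[
S(t)\le\max\big\{S(t_1),\ \exp(Ct^{1/50})\,S(t/2)\big\}\qquad(t\le n).
\]
Iterating, and using $S(t_1)\le e^{C(t_1+1)}$, we find $S(n)\le\exp(Cn^{1/50})$. By \eqref{eq:step}, the same kind of bound holds for $\Phi(t)$ when $n/2\le t\le n$. Finally, a ball $B$ of radius $\exp(-\sqrt n)$ is covered by balls of radius $\exp(-t^{2/3})$ of total volume at most $Cm(B)$.
\end{proof}

\section{Smoothing across the stable foliation}\label{sec:smoothing}

The bound $\Theta_n$ still tends to infinity. To remove this loss, we show that a density which is regular at a very small scale becomes regular at a much larger one, once it is averaged along stable leaves.

Put $\epsilon_n=\exp(-\sqrt n)$ and $n'=\lceil\sqrt n\rceil$. Fix a smooth, even, non-zero function $\vartheta\ge0$ supported in $(-1,1)$, and define
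\[
\nu_n(z,y)=b_d\,\epsilon_n^{-d}\,\vartheta\big(\dist(z,y)/\epsilon_n\big),\qquad
\kappa_n(x,p)=b_s\,n^s\,\vartheta\big(n\dist(x,p)\big).
\]
Here $b_k$ is the inverse of $\int_{\R^k}\vartheta(|v|)\,dv$. In either variable, $\nu_n$ has integral $1+O(\epsilon_n)$ over $M$, and $\kappa_n$ has integral $1+O(1/n)$ over the plaque centred at the other variable. Let
\[
\cM_nh(y)=\int\nu_n(z,y)h(z)\,dm(z),\qquad
\cK_nu(x)=\int_{W(x)}\kappa_n(x,p)u(p)\,d\vol(p),
\]
with $\cK_nu=0$ outside $U$. The operator
\[
P_n=\cK_n\cL^n\cM_n
\]
preserves the class of functions supported in $U_0$, when $n$ is large.

\begin{proposition}\label{prop:smoothing}
Almost surely, for all large $n$ and all bounded $h\ge0$ supported in $U_0$,
\begin{align}
\|P_nh\|_\infty&\le Cn^s\Theta_n\|h\|_1,\label{eq:sup}\\
\|P_nh-\cM_{n'}P_nh\|_1&\le\exp(-c_0n^{1/10})\,\|h\|_\infty .\label{eq:smooth}
\end{align}
\end{proposition}

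Write $H_z=\cK_n\cL^n\nu_n(z,\cdot)$, so that $P_nh=\int h(z)H_z\,dm(z)$. The proposition rests on a second moment estimate.

\begin{lemma}\label{lem:second}
If $n$ is large, $x,x'\in U$ and $\dist(x,x')\le\epsilon_{n'}$, then
\[
\E\int_{U_0}\big(H_z(x)-H_z(x')\big)^2\,dm(z)\le\exp(-c_0n^{1/10}).
\]
\end{lemma}

\begin{proof}
We now use the scale $j=\lceil n^{1/10}\rceil$, and put $i=n-\ell$. We sort orbits according to their position at time $i$. Choose a partition of unity $(\chi_c)_{c\in\cC_j}$ with $\chi_c$ supported in $B(c,2\rho)$. Choose also functions $0\le\zeta_c\le1$, equal to $1$ on $B(c,4\rho)$ and supported in $B(c,5\rho)$. All of them can be taken $C\rho^{-1}$-Lipschitz. For $z\in U_0$ let $v=\nu_n(z,\cdot)$ and
\begin{gather*}
v_c=v\cdot\chi_c\circ g^i,\qquad
v_c^*=v_c\prod_{0\le\tau\le n,\ \tau\ne i}(1-\zeta_c\circ g^\tau),\\
v^c=v\prod_{0\le\tau\le n}(1-\zeta_c\circ g^\tau).
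\end{gather*}
Thus $v_c^*$ keeps the orbits which visit $c$ only at time $i$, and $v^c$ keeps those which never do. The images of all these functions under $\cL^n$ have Lipschitz norm at most $e^{Cn}$.

Put $I(u)=\cK_nu(x)-\cK_nu(x')$. Let $I_c$ be the same functional, formed with the plaques of the map $g_c$ in which $\omega_c=0$. For $u\ge0$ supported in $U$, put
\[
Z(u)=\cK_n\cL^nu(x)+\cK_n\cL^nu(x')\le Cn^s\int u\,d(\w_{x,n}+\w_{x',n}).
\]
Then $|I(\cL^nu)|\le Z(u)$, and the quantity to be estimated is $I(\cL^nv)^2$.

Call $c$ \emph{far} if the tubes $T_{n^3}(g_c,x)$ and $T_{n^3}(g_c,x')$ avoid $B(c,3\rho)$, and \emph{near} otherwise. This does not depend on $\omega_c$. For far $c$, (S3) and \eqref{eq:lipmove} give $|I(u)-I_c(u)|\le e^{-n^2}\|u\|_{\Lip}$. Define
\[
\Xi=\sum_{c\text{ far}}I_c(\cL^nv_c^*)\,I_c(\cL^nv^c).
\]
Expand $I(\cL^nv)^2=\sum_cI(\cL^nv_c)\,I(\cL^nv)$. In the terms with $c$ far, replace $v_c$ by $v_c^*$, then $v$ by $v^c$, and then $I$ by $I_c$. This gives
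\begin{equation}\label{eq:errors}
\begin{aligned}
|I(\cL^nv)^2-\Xi|\le{}&Z(v)\sum_{c\text{ near}}Z(v_c)+Z(v)\sum_cZ(v_c-v_c^*)\\
&+\sum_cZ(v_c)Z(v-v^c)+e^{-n}.
\end{aligned}
\end{equation}

\emph{The errors.} The right hand side is always at most $e^{Cn}$, so the complement of $\cG_n$ contributes at most $e^{Cn-n^2}$ to its expectation. On $\cG_n$, Proposition~\ref{prop:growth} and Lemma~\ref{lem:returns}(i) give
\[
Z(v)\le Cn^s\Theta_n,\qquad Z(v_c)\le Cn^s\lambda^{-\ell}\Theta_n .
\]
By bounded overlap, $\sum_c(v-v^c)\le Cnv$. So the third term in \eqref{eq:errors} is at most $n^C\lambda^{-\ell}\Theta_n^2$.

If $c$ is near, then $T_{2n^3}(g,x)$ or $T_{2n^3}(g,x')$ meets $B(c,4\rho)$. For otherwise $g_c=g$ on these tubes. By (S3), the plaques of the two maps at $g^\tau x$ and $g^\tau x'$ would then be $e^{-n^2}$-close for $\tau\le n^3$, and $c$ would be far. Hence $\sum_{c\text{ near}}v_c$ is at most $v$, and it vanishes at $y$ unless $g^iy$ is within $6\rho$ of one of $4n^3+2$ plaques. By Lemma~\ref{lem:returns}(i), the first term in \eqref{eq:errors} is also at most $n^C\lambda^{-\ell}\Theta_n^2$.

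The sum $\sum_c(v_c-v_c^*)$ is at most $v$. It vanishes at $y$ unless $\dist(g^iy,g^\tau y)\le7\rho$ for some $\tau\ne i$, and in that case $\min(i,\tau)$ is a return of $y$ with $\Gamma=\emptyset$. Now integrate in $z$, using $\int_{U_0}\nu_n(z,y)\,dm(z)\le2\cdot\one_U(y)$. By Lemma~\ref{lem:returns}(ii) with $k=1$, the integral of the second term in \eqref{eq:errors} is at most $n^C\lambda^{-\ell}\Theta_n^3$.

Since $\ell\ge c_0n^{1/10}$, all three bounds are at most $\exp(-c_0n^{1/10})$.

\emph{The main term.} The function $\cL^nv^c$ does not depend on $\omega_c$, because the orbits which contribute to it avoid $B(c,3\rho)$. For the same reason,
\[
\cL^nv_c^*=\cL_c^{\ell-1}(a_c\,\cL u_c),
\]
where
\[
a_c=\prod_{\tau<\ell}(1-\zeta_c\circ g_c^\tau),\qquad
u_c=\chi_c\,\cL_c^i\Big(v\prod_{\tau<i}(1-\zeta_c\circ g_c^\tau)\Big)
\]
do not depend on $\omega_c$. We have $\int u_c\,dm\le2$ and $\|a_c\|_{\Lip}\le e^{Cj}$. Moreover, $\cL_c^{\ell-1}$ has norm at most $e^{Cj}$ on Lipschitz functions. Lemma~\ref{lem:kick} therefore gives $\|\E_c\,\cL^nv_c^*\|_{\Lip}\le e^{Cj^2}$. By (S3) and \eqref{eq:lipmove},
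\[
|\E_c\,I_c(\cL^nv_c^*)|\le Cn^{s+1}\epsilon_{n'}^\alpha\,e^{Cj^2}.
\]
For far $c$ we also have $|I_c(\cL^nv^c)|\le Z(v)+1$, and $\E Z(v)\le Cn^s\Theta_n$. Integrating each term of $\Xi$ first in its own variable $\omega_c$, we conclude that
\[
|\E\,\Xi|\le n^C\rho^{-d}e^{Cj^2}\Theta_n\,\epsilon_{n'}^\alpha .
\]
Here $j^2\le Cn^{1/5}$, while $\epsilon_{n'}\le\exp(-n^{1/4})$. So $|\E\,\Xi|\le\exp(-c_0n^{1/4})$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smoothing}]
By the Borel--Cantelli lemma, almost surely $\cG_n$ holds for all large $n$. On $\cG_n$ we have $H_z\le Cn^s\Theta_n$, which gives \eqref{eq:sup}. Next, let
\[
Y_n=\int_{U_0}\iint_{U\times U}|H_z(x)-H_z(x')|\,\nu_{n'}(x',x)\,dm(x)\,dm(x')\,dm(z).
\]
By Lemma~\ref{lem:second} and the Cauchy--Schwarz inequality, $\E Y_n\le\exp(-c_0n^{1/10})$. Markov's inequality and Borel--Cantelli give the same bound for $Y_n$ itself, with a smaller $c_0$, almost surely for all large $n$. Finally,
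\[
\|P_nh-\cM_{n'}P_nh\|_1\le Y_n\|h\|_\infty+C\epsilon_{n'}\|P_nh\|_1 ,
\]
and the last term is negligible by \eqref{eq:sup}.
\end{proof}

\section{Physical measures}\label{sec:physical}

From now on we fix a map $g$ satisfying the conclusion of Proposition~\ref{prop:smoothing}. No further perturbation is made.

\subsection{Uniform integrability}

Let $\cT$ be the set of Borel functions $\psi:U\to[0,1]$ which are $1$-Lipschitz along each plaque, for the leaf distance. If $\psi\in\cT$, then $\psi\circ g\in\cT$.

\begin{lemma}\label{lem:slide}
If $n$ is large, $\psi\in\cT$, and $u\ge0$ is supported in $g(U)$, then
\[
\Big|\int\psi\,\cK_nu\,dm-\int\psi\,u\,dm\Big|\le Cn^{-\alpha}\int u\,dm .
\]
\end{lemma}

\begin{proof}
The first integral equals
\[
\int\!\!\int_{W(x)}\psi(x)\kappa_n(x,p)u(p)\,d\vol(p)\,dm(x).
\]
Only pairs at leaf distance at most $2/n$ contribute. Disintegrate $m$ in foliation boxes and exchange the two integrations along the leaf. By (S4), this replaces $d\vol(p)\,dm(x)$ by $(1+O(n^{-\alpha}))\,d\vol(x)\,dm(p)$. Now use $|\psi(x)-\psi(p)|\le2/n$ and the normalization of $\kappa_n$.
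\end{proof}

\begin{proposition}\label{prop:ui}
For every $\eta>0$ there is $C_\eta$ such that
\[
\limsup_{t\to\infty}\int(\psi\circ g^t)\,h\,dm\le\eta+C_\eta\int_U\psi\,dm
\]
for every $\psi\in\cT$ and every probability density $h$ on $U$.
\end{proposition}

\begin{proof}
Replacing $h$ by $\cL h$ and approximating in $L^1$, we may assume that $h$ is Lipschitz and supported in $U_0$. Fix a large integer $N$. For $n\ge N$, define
\[
n_0=n,\qquad n_{a+1}=n_a'=\lceil\sqrt{n_a}\rceil,
\]
and stop at the last term $n_A$ which is at least $N$. Then $n_A\le N^2$ and $A=O(\log\log n)$. When $n$ increases by one, $n_0+\dots+n_A$ increases by at most $N+O(\log\log n)$. So every large $t$ can be written as
\[
t=\tau+n_0+\dots+n_A,\qquad 0\le\tau\le\log t,\quad n_0\ge t/2 .
\]

Put $h_0=\cL^\tau h$ and $h_{a+1}=P_{n_a}h_a$. By Lemma~\ref{lem:slide} with $\psi=1$, step $a$ multiplies the mass by $1+O(n_a^{-\alpha})$. Since $\sum_an_a^{-\alpha}\le CN^{-\alpha}$, all masses are at most $2$. We have $\|h_0\|_{\Lip}\le t^C$ for large $t$. Together with \eqref{eq:sup} and $n_{a-1}\le n_a^2$, this gives
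\[
\|h_a\|_\infty\le\exp(2n_a^{1/20})\qquad(0\le a\le A).
\]
It follows that
\[
\|h_a-\cM_{n_a}h_a\|_1\le1/n_a\qquad(0\le a\le A).
\]
For $a=0$ this comes from the Lipschitz bound, and for $a\ge1$ from \eqref{eq:smooth} applied to $h_{a-1}$. Applying Lemma~\ref{lem:slide} to $u=\cL^{n_a}\cM_{n_a}h_a$, we obtain, for every $\psi\in\cT$,
\[
\Big|\int\psi\,h_{a+1}\,dm-\int(\psi\circ g^{n_a})\,h_a\,dm\Big|\le Cn_a^{-\alpha}.
\]
Since $\cT$ is closed under composition with $g$, these estimates add up to
\[
\int(\psi\circ g^t)\,h\,dm\le CN^{-\alpha}+\int\psi\,h_{A+1}\,dm .
\]
By \eqref{eq:sup}, $h_{A+1}\le CN^{2s}\Theta_{N^2}$. It remains to choose $N$ with $CN^{-\alpha}\le\eta$.
\end{proof}

\subsection{Finiteness and ergodicity}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $\cI$ be the $\sigma$-algebra of Borel sets $A\subset U$ such that $\one_A\circ g=\one_A$ on $U$ and $\one_A$ is constant on $U\cap W(x)$ for every $x\in U$. Suppose $A\in\cI$ has positive volume. Proposition~\ref{prop:ui}, with $\psi=\one_A$, $h=\one_A/m(A)$ and $\eta=1/2$, gives $m(A)\ge1/(2C_{1/2})$. Thus, modulo null sets, $U$ is a finite union of atoms of $\cI$. Fix one of them, call it $A$, and let $h=\one_A/m(A)$.

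Let $\varphi:M\to[-1,1]$ be Lipschitz and write $\varphi_n=\frac1n\sum_{t<n}\varphi\circ g^t$. By (S1), $\varphi_n$ has Lipschitz constant $O(1/n)$ along plaques. So $\limsup\varphi_n$ and $\liminf\varphi_n$ are $\cI$-measurable. They are therefore equal to constants $b^+$ and $b^-$ almost everywhere on $A$. We claim that $b^+=b^-$.

Given $\eta>0$, consider
\[
\psi_T=\one_A\cdot\min\Big\{1,\ \eta^{-1}\Big(b^+-\eta-\max_{N\le n\le T}\varphi_n\Big)_+\Big\}.
\]
Fix $N$ so large that $\psi_T\in\cT$ for all $T\ge N$. As $T\to\infty$, $\psi_T$ decreases to $0$ almost everywhere. Fix $T$ with $C_\eta\int\psi_T\,dm\le\eta$. Then
\[
\limsup_{t\to\infty}\int(\psi_T\circ g^t)\,h\,dm\le2\eta .
\]
Cut the orbit of a point $y\in A$ into consecutive blocks, as follows. If $\psi_T(g^ty)<1$, there is a block of length at most $T$, starting at time $t$, on which the average of $\varphi$ exceeds $b^+-2\eta$. If $\psi_T(g^ty)=1$, take a block of length one. This gives
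\[
n\varphi_n(y)\ge n(b^+-2\eta)-2T-2\sum_{t<n}\psi_T(g^ty).
\]
Integrating, we get $\liminf_n\int\varphi_nh\,dm\ge b^+-6\eta$. The same argument for $-\varphi$ gives $\limsup_n\int\varphi_nh\,dm\le b^-+6\eta$. As $\eta$ is arbitrary, the claim follows.

Now let $\varphi$ run over a countable set of Lipschitz functions with dense span in $C^0(M)$. We find an invariant probability $\mu_A$ whose basin contains almost every point of $A$. These finitely many measures are physical, and their basins cover almost all of $U$.

It remains to prove that $\mu_A$ is ergodic. Let $b=\int\varphi\,d\mu_A$. For large $n$, the function $\psi=\frac12\one_A|\varphi_n-b|$ belongs to $\cT$. Since $\mu_A$ is the Ces\`aro limit of the measures $g^t_*(h\,m)$, Proposition~\ref{prop:ui} gives
\[
\int|\varphi_n-b|\,d\mu_A\le2\eta+C_\eta\int_A|\varphi_n-b|\,dm .
\]
The last integral tends to zero. Hence $\varphi_n\to b$ in $L^1(\mu_A)$ for every Lipschitz $\varphi$, which implies ergodicity.
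\end{proof}

\section{Examples}

\begin{proof}[Proof of Corollary~\ref{cor:conservative}]
The angle between $E^s$ and $E^{cu}$ is bounded below. Since $f$ preserves volume, the product $|\det(Df^n|E^s)|\,|\det(Df^n|E^{cu})|$ is bounded away from zero. The first factor decays exponentially, so the second grows exponentially. Thus $f\in\cP^1(M)$. This set is $C^1$-open, and Theorem~\ref{thm:main} applies in it.
\end{proof}

\begin{example}
The corollary applies to every toral automorphism with an eigenvalue off the unit circle. Take for $E^s$ the sum of the generalized eigenspaces with eigenvalues inside the circle. It also applies to the time-one map of every volume preserving Anosov flow, and to every compact group extension of a conservative Anosov diffeomorphism. In these examples the centre may have any dimension, and the central exponents of nearby maps are not controlled.
\end{example}

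\begin{example}
At the classical parameters, the Lorenz equations have a robust singular-hyperbolic attractor \cite{Tuc02,MPP04}. It carries a dominated splitting $E^s\oplus E^{cu}$ in which $E^s$ is contracted and area in $E^{cu}$ is expanded. After extending the flow to $S^3$, its time-$T$ map belongs to $\cP^\infty(U)$ for a suitable trapping region $U$. So does the period map of every small $T$-periodic forcing of the equations \cite{TS08}.

A small perturbation of a period map is isotopic to it through small perturbations, and is thus realized by a small additional forcing. By Theorem~\ref{thm:main}, a $C^\infty$-dense set of small periodic forcings of the Lorenz equations have finitely many ergodic physical measures, whose basins cover almost all of $U$.
\end{example}

\end{document}
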